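\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\nn}{\mathbb{N}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\SB}{\mathbf{SB}}
\newcommand{\At}{\operatorname{At}}

\begin{document}

\title{The Isomorphism Class of $L_1$ is Complete Analytic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The separable Banach spaces isomorphic to a given space always form an analytic set. We prove that for $L_1[0,1]$ this set is complete analytic, and so is not Borel. In the first part of the paper we assign to each tree $T$ on $\nn$, in a Borel way, a complemented subspace $X_T$ of $L_1$. This space is isomorphic to $L_1$ if $T$ is ill-founded and contains no copy of $L_1$ if $T$ is well-founded. In the second part we deduce the complexity result and several genericity results. For example, if an operator between separable spaces factors the identity of every complemented subspace of $L_1$ not isomorphic to $L_1$, then it factors the identity of $L_1$. We also obtain the case $p=1$ of the theorem of Bourgain, Rosenthal and Schechtman on $\omega_1$-chains of complemented subspaces of $L_p$.
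\end{abstract}

\maketitle

\section{Introduction}

Descriptive set theory entered the study of universal Banach spaces through the work of J. Bourgain \cite{Bou80}, and B. Bossard \cite{Bos} supplied the framework now in use. In this framework the separable Banach spaces form a standard Borel space and each isomorphism class is an analytic set. One then asks which isomorphism classes are Borel, that is, which spaces can be recognized without quantifying over all possible isomorphisms. The answer is known for $c_0$, for $C(2^\nn)$, and for $\ell_p$ and $L_p$ when $1<p<\infty$. For $L_1=L_1[0,1]$ the question was recorded as open in June 2026 by R. J. Smith \cite{Sm}, who refers to G. Godefroy's \cite[Problem 3.2]{Go1}.

The main result of this paper settles that question: \emph{the isomorphism class of $L_1$ is complete analytic}. The same holds for $L_1\oplus Z$ whenever $Z$ is separable and does not contain $L_1$. Our second objective is to show that the complemented subspaces of $L_1$ which are not isomorphic to $L_1$ form a generic class, in the sense that anything separable which accommodates all of them must accommodate $L_1$.

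Our strategy is the one by which K. Beanland and R. M. Causey \cite{BC} prove that operator ideals are generic. They index operators by trees, so that well-founded trees give members of the ideal while long branches carry a prescribed space, and they combine this with the analyticity of factorization. We do this with \emph{projections on $L_1$}. For $1<p<\infty$ suitable projections on $L_p$ were found by Bourgain, H. P. Rosenthal and G. Schechtman \cite{BRS}. They can be realized on spans of Walsh functions supported on the branches of a tree. These projections are unbounded on $L_1$, where even the span of the Rademacher functions is uncomplemented. The closest earlier work for $p=1$ is \cite{Bou81}, in which Bourgain used tree-indexed operators on $L_1$ to build $\mathcal{L}_1$-spaces of arbitrarily large ordinal index which do not contain $L_1$. That construction does not give complemented subspaces of $L_1$, and complementation is what allows us to recognize $L_1$ itself in the ill-founded case.

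We replace the projections of \cite{BRS} by a semigroup which erases randomly chosen subtrees. It is a tree version of Rosenthal's convolution by a biased coin \cite{Ro}. The space $X_T$ is a Besov-type space of this semigroup. Defining such spaces by resolvents, and exhibiting them as retracts of vector-valued sequence spaces, are classical ideas from interpolation theory \cite{Ko,Tr}. Detecting copies of $L_1$ by the atoms of a kernel goes back to N. J. Kalton \cite{Ka} and to P. Enflo and T. W. Starbird \cite{ES}. The main work here is to show that the erasing semigroup of a well-founded tree destroys all such atoms.

Section 2 contains the definitions and the known results we use. In section 3 we construct the spaces $X_T$ and treat ill-founded trees. In section 4 we treat well-founded trees. In section 5 we prove the complexity and genericity theorems.

\section{Basic Definitions, Trees and Isomorphism Classes}

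All Banach spaces are real and all operators are bounded and linear. We write $X\cong Y$ if $X$ and $Y$ are isomorphic. An operator $A$ \emph{factors through} an operator $B$ if $A=DBC$ for some operators $C,D$. An operator \emph{fixes a copy of $L_1$} if it is an isomorphism on some subspace isomorphic to $L_1$.

\subsection{Trees}
Let $\nn=\{1,2,\ldots\}$ and let $\nn^{<\nn}$ be the set of finite sequences in $\nn$, including the empty sequence $\varnothing$. We write $|s|$ for the length of $s$, and $s\preceq t$ if $t$ extends $s$. The \emph{children} of $s$ are the sequences $s\smallfrown n$, $n\in\nn$. A \emph{tree} is a non-empty subset of $\nn^{<\nn}$ closed under initial segments. The trees form a closed subset $Tr$ of $2^{\nn^{<\nn}}$. A tree is \emph{ill-founded} if it has an infinite branch and \emph{well-founded} otherwise. The corresponding subsets of $Tr$ are $IF$ and $WF$. The order of $T\in WF$ is denoted by $o(T)$, and it takes arbitrarily large countable values.

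An analytic set is \emph{complete analytic} if every analytic set is its preimage under some Borel map. Such a set is not Borel.

\begin{fact}[{\cite[27.1 and 31.2]{Ke}}]\label{trees}
The set $IF$ is complete analytic, so $WF$ is not analytic. If $\mathcal{A}\subset WF$ is analytic, then $\sup\{o(T):T\in\mathcal{A}\}<\omega_1$.
\end{fact}

\subsection{Isomorphism classes}
Let $\SB$ be the set of closed linear subspaces of $C(2^\nn)$. Its Borel structure is generated by the sets $\{X:X\cap O\neq\varnothing\}$ with $O$ open. For a separable space $X$ put $\langle X\rangle=\{Z\in\SB:Z\cong X\}$.

\begin{fact}\label{analytic}
\begin{enumerate}[(i)]
\item Isomorphism and isomorphic embeddability are analytic relations on $\SB$ \cite{Bos}.
\item If $A$ is an operator between separable spaces, then the set of $X\in\SB$ whose identity factors through $A$ is analytic \cite[Sections 5.1 and 5.2]{BC}.
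\end{enumerate}
\end{fact}

For comparison with our result, we list what is known about some other classical spaces.
\begin{itemize}
\item The class $\langle\ell_2\rangle$ is Borel \cite{Bos}, and so is $\langle\ell_p\rangle$ for every $1<p<\infty$ \cite{Go2}.
\item The class $\langle C(2^\nn)\rangle$ is not Borel \cite[33.26]{Ke}, and O. Kurka \cite{Ku} proved that $\langle c_0\rangle$ is complete analytic.
\item For $1<p<\infty$, $p\neq2$, the class $\langle L_p\rangle$ is not Borel. This is derived from \cite{BRS} in \cite{Bos}, and it was extended to reflexive Orlicz spaces in \cite{Gh}.
\end{itemize}

\subsection{The space $L_1$}
Every operator $B$ between $L_1$-spaces has a modulus $|B|$. This is a positive operator of the same norm, and it satisfies $|B^*\varphi|\leqslant |B|^*|\varphi|$ for all $\varphi\in L_\infty$ (see \cite[Chapter IV]{Sch}). We also need the following results. The first is Pe\l czy\'nski's decomposition method, applied with $L_1\cong\ell_1(L_1)$. The other two are due to Enflo and Starbird \cite{ES}; see also \cite{Ka}.

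\begin{fact}\label{L1}
\begin{enumerate}[(i)]
\item A complemented subspace of $L_1$ which contains a complemented copy of $L_1$ is isomorphic to $L_1$.
\item Every subspace of $L_1$ isomorphic to $L_1$ contains a copy of $L_1$ which is complemented in $L_1$.
\item If $S$ is an operator on $L_1$, then $S$ or $I-S$ fixes a copy of $L_1$.
\end{enumerate}
\end{fact}

Only item (i) is needed to prove that $\langle L_1\rangle$ is complete analytic.

\section{The Spaces $X_T$: Positive Results}

This section is devoted to the following theorem.

\begin{theorem}\label{positive}
There are a space $Y$ isometric to $L_1$ and projections $P_T$ on $Y$, $T\in Tr$, whose ranges $X_T$ have the following properties.
\begin{enumerate}[(i)]
\item $\|P_T\|\leqslant 288$ for every $T$.
\item The map $T\mapsto X_T$ is Borel into $\SB$, when $Y$ is identified with a subspace of $C(2^\nn)$.
\item If $T$ is ill-founded, then $X_T\cong L_1$.
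\end{enumerate}
\end{theorem}

\subsection{Erasing subtrees}
Let $\Gamma=\nn^{<\nn}\setminus\{\varnothing\}$ and let $G=\{-1,1\}^\Gamma$ with its Haar probability $m$. For finite $F\subset\Gamma$ let $\chi_F(x)=\prod_{s\in F}x(s)$. These Walsh functions span a dense subspace of $L_1(G)$. For $U\subset\Gamma$ and $x,y\in G$, let $x_Uy$ be the point which agrees with $x$ on $U$ and with $y$ off $U$. Put
$$E_Uf(x)=\int f(x_Uy)\,dm(y).$$
Thus $E_U\chi_F=\chi_F$ if $F\subset U$, and $E_U\chi_F=0$ otherwise. For a tree $T$ we write $E_T$ for $E_{T\cap\Gamma}$.

For $t>0$ let $\pp_t$ be the product probability on $\{0,1\}^\Gamma$ for which
$$\pp_t\{\omega:\omega(s)=1\}=\exp(-t2^{-|s|}),\qquad s\in\Gamma.$$
Put
$$U(\omega)=\{s\in\Gamma:\omega(u)=1\text{ whenever }\varnothing\neq u\preceq s\}.$$
So a zero at $s$ erases $s$ and all of its extensions. Define operators on $L_1(G)$ by
$$N_tf=\int E_{U(\omega)}f\,d\pp_t(\omega),\qquad R_kf=\int_0^\infty 2^ke^{-2^kt}N_tf\,dt\quad(k\geqslant1),\qquad R_0=0.$$
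These are positive contractions. Let $z(F)$ be the sum of $2^{-|u|}$ over all $u\in\Gamma$ which have an extension in $F$, the members of $F$ included. Then
\begin{equation}\label{multiplier}
N_t\chi_F=e^{-tz(F)}\chi_F,\qquad R_k\chi_F=\frac{2^k}{2^k+z(F)}\chi_F\quad(k\geqslant 1).
\end{equation}
In particular $t\mapsto N_t$ is strongly continuous, all the operators $E_U,N_t,R_k$ commute, and the adjoint of each is its restriction to $L_\infty(G)$.

For $k\geqslant1$ put
\begin{align*}
D_k&=R_k-R_{k-1}=R_k(I-R_{k-1})-R_{k-1}(I-R_k),\\
V_k&=2R_k(I-R_k)+2R_{k-1}(I-R_{k-1})+R_k(I-R_{k-1})+R_{k-1}(I-R_k).
\end{align*}

\begin{lemma}\label{estimates}
\begin{enumerate}[(i)]
\item $\|R_j(I-R_k)\|\leqslant2^{1+j-k}$ for all $j,k\geqslant0$.
\item $\|V_k\|\leqslant 12$ and $\|D_jV_k\|\leqslant96\cdot2^{-|j-k|}$ for all $j,k\geqslant1$. Also $\sum_j\|D_jR_1\|<\infty$.
\item $\sum_{k=1}^\infty V_kD_kf=f$ for every $f\in L_1(G)$.
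\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ We always have $\|R_j(I-R_k)\|\leqslant2$, which settles the case $j\geqslant k$. The case $j=0$ is trivial. If $1\leqslant j<k$, then \eqref{multiplier} gives $R_j(I-R_k)=2^{j-k}R_k(I-R_j)$.

$(ii)$ Both $D_k$ and $V_k$ are linear combinations of the operators $R_a(I-R_b)$ with $a,b\in\{k-1,k\}$. The absolute values of the coefficients add up to $2$ and $6$, respectively. Hence $\|V_k\|\leqslant 12$. Let $a,b\in\{j-1,j\}$ and $c,d\in\{k-1,k\}$. If $j\leqslant k$, then
$$\|R_a(I-R_b)R_c(I-R_d)\|\leqslant\|R_a(I-R_d)\|\,\|R_c(I-R_b)\|\leqslant 2^{2+j-k}\cdot 2.$$
The case $j\geqslant k$ is symmetric, and the bound on $\|D_jV_k\|$ follows. Finally,
$$\|D_jR_1\|\leqslant\|R_1(I-R_{j-1})\|+\|R_1(I-R_j)\|\leqslant 2^{4-j}.$$

$(iii)$ Let $h(u)=3u^2-2u^3$. We have the polynomial identity
$$h(u)-h(v)=(u-v)\big(2u(1-u)+2v(1-v)+u(1-v)+v(1-u)\big).$$
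Therefore $\sum_{k=1}^nV_kD_k=h(R_n)$. These operators have norm at most $5$, and $h(R_n)\chi_F\to\chi_F$ for each $F$ by \eqref{multiplier}.
\end{proof}

\subsection{The projections}
Let $Y=(\oplus_{k=1}^\infty L_1(G))_{\ell_1}=L_1(\nn\times G)$, which is isometric to $L_1$. Define $Q:Y\to L_1(G)$, $J:L_1(G)\to Y$ and $P_T:Y\to Y$ by
$$Qy=\sum_{k=1}^\infty V_ky_k,\qquad Jf=(D_jR_1f)_{j=1}^\infty,\qquad P_Ty=(D_jE_TQy)_{j=1}^\infty.$$
By Lemma \ref{estimates}(ii) these operators are bounded, and
$$\|P_Ty\|\leqslant\sum_k\sum_j\|D_jV_k\|\,\|y_k\|\leqslant288\|y\|.$$
By Lemma \ref{estimates}(iii) we have $QP_T=E_TQ$, and hence $P_T^2=P_T$. We set $X_T=P_T(Y)$. Lemma \ref{estimates}(iii) also gives
\begin{equation}\label{through}
QJ=R_1,\qquad\text{and}\qquad Jf=P_TJf\in X_T\quad\text{whenever }E_Tf=f.
\end{equation}

\begin{proof}[Proof of Theorem \ref{positive}]
We have just proved $(i)$.

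$(ii)$ The space $X_T$ is the closed span of the vectors $(D_jV_k\chi_F)_{j=1}^\infty$, where $k\in\nn$ and $F\subset T\cap\Gamma$ is finite. These vectors do not depend on $T$. An open set $O$ meets $X_T$ exactly when it contains a finite linear combination of them. So $\{T:X_T\cap O\neq\varnothing\}$ is open.

$(iii)$ Let $\beta\subset T\cap\Gamma$ be the set of non-empty nodes of an infinite branch. Let $H=E_\beta(L_1(G))$, which is isometric to $L_1$. Each $E_U$ maps $H$ into itself, and it is the identity on $H$ when $\beta\subset U$. Since $\sum_{s\in\beta}2^{-|s|}=1$, we have $\pp_t\{\beta\subset U(\omega)\}=e^{-t}$. Now $\int_0^\infty2e^{-2t}e^{-t}\,dt=2/3$, so
$$\|R_1f-\tfrac23f\|\leqslant\tfrac13\|f\|\qquad(f\in H).$$
Thus $R_1$ is invertible on $H$. By \eqref{through}, $J$ maps $H$ into $X_T$ and $E_\beta QJ|_H=R_1|_H$. Hence $X_T$ contains a complemented copy of $H$, and Fact \ref{L1}(i) gives $X_T\cong L_1$.
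\end{proof}

\begin{remark}
The proof of $(ii)$ shows that $X_T$ is the completion of the Walsh polynomials in the coordinates of $T$ under the norm $\sum_k\|D_kf\|_{L_1(G)}$. This is the Besov-type description mentioned in the introduction.
\end{remark}

\section{The Spaces $X_T$: Negative Results}

We now show that the branch used in the last proof was necessary. For a later application we treat countably many trees at once.

\begin{theorem}\label{negative}
Let $(T_n)_n$ be a finite or infinite sequence of well-founded trees. Then $(\oplus_nX_{T_n})_{\ell_1}$ contains no complemented copy of $L_1$. Consequently, it contains no copy of $L_1$ at all.
\end{theorem}

We first isolate a property of operators which is incompatible with factoring the identity of $L_1$. We then prove one lemma about atoms and one about trees, and combine them to verify this property.

\subsection{Diffuse operators}
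Let $\mathcal{D}_n$ be the partition of $[0,1)$ into half-open dyadic intervals of length $2^{-n}$.

\begin{definition}
Let $\mu$ be $\sigma$-finite and let $C:L_1(\mu)\to L_1$ be an operator. Put
$$M_n(C)=\max_{K\in\mathcal{D}_n}|C^*1_K|\in L_\infty(\mu).$$
We call $C$ \emph{diffuse} if $\int M_n(C)g\,d\mu\to0$ for every $g\in L_1(\mu)$.
\end{definition}

Since $0\leqslant M_n(C)\leqslant\|C\|$, it is enough to test $g=1$ when $\mu$ is finite.

\begin{lemma}\label{diffuse}
\begin{enumerate}[(i)]
\item The diffuse operators from $L_1(\mu)$ to $L_1$ form a norm closed linear subspace.
\item An operator on a countable $\ell_1$-sum of spaces $L_1(\mu_k)$ is diffuse if its restriction to each summand is diffuse.
\item If $C:L_1(\mu)\to L_1$ is diffuse and $B:L_1\to L_1(\mu)$ is any operator, then $CB$ is not the identity.
\end{enumerate}
\end{lemma}

\begin{proof}
Item $(i)$ holds because $M_n$ is subadditive and absolutely homogeneous, with $M_n(C)\leqslant\|C\|$. For $(ii)$, the restriction of $M_n(C)$ to the $k$-th measure space is $M_n(C|_{L_1(\mu_k)})$, and it suffices to test functions $g$ supported in finitely many summands. For $(iii)$, suppose $CB$ is the identity. Then almost everywhere
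$$1=\max_{K\in\mathcal{D}_n}|B^*C^*1_K|\leqslant|B|^*M_n(C).$$
Integrating gives $1\leqslant\int M_n(C)\,(|B|1)\,d\mu$ for all $n$, so $C$ is not diffuse.
\end{proof}

\subsection{Atoms of kernels}
Fix a positive operator $A:L_1(G)\to L_1$. It has a kernel, by which we mean a bounded weak$^*$-Borel map $x\mapsto\alpha_x$ from $G$ to the positive measures on $[0,1]$ such that, for each Borel set $K$,
$$(A^*1_K)(x)=\alpha_x(K)\quad\text{for almost every }x.$$
Indeed, apply the Riesz representation theorem to $\varphi\mapsto A^*\varphi(x)$ on a countable dense rational subspace of $C[0,1]$, and then use the weak$^*$ continuity of $A^*$. The mean $\int\alpha_x\,dm(x)$ is the measure with density $A1$, so it has no atoms.

For $U\subset\Gamma$ and $x\in G$ put
$$\alpha_x^U=\int\alpha_{x_Uy}\,dm(y),\qquad\At(U,x)=\{a\in[0,1]:\alpha_x^U(\{a\})>0\}.$$
The measure $\alpha^U_x$ depends only on $U$ and $x|_U$. The map $(U,x,a)\mapsto\alpha_x^U(\{a\})$ is Borel on $2^\Gamma\times G\times[0,1]$ (see \cite[17.25]{Ke}).

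\begin{lemma}\label{atoms}
\begin{enumerate}[(i)]
\item If $U$ is finite, then $\At(U,x)=\varnothing$ for every $x$.
\item The set
$$\mathcal{N}=\{(U,V,x):\At(U,x)\cap\At(V,x)\not\subset\At(U\cap V,x)\}$$
is Borel, and $m\{x:(U,V,x)\in\mathcal{N}\}=0$ for all $U,V\subset\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ The mean $\int\alpha_y\,dm(y)$ is the average of the measures $\alpha_x^U$ over the $2^{|U|}$ values of $x|_U$. Since the mean has no atoms, none of these measures has an atom.

$(ii)$ Put $W=U\cap V$ and
$$\psi(U,V,x)=(\alpha_x^U\otimes\alpha_x^V)\big(\{(a,a):a\notin\At(W,x)\}\big)=\sum_{a\notin\At(W,x)}\alpha_x^U(\{a\})\,\alpha_x^V(\{a\}).$$
The function $\psi$ is Borel and $\mathcal{N}=\{\psi>0\}$. Fix $U$, $V$ and $x|_W$, and regard the other coordinates of $x$ as random. The measure $\gamma=\alpha_x^W$ is then fixed. The random measures $\alpha_x^U$ and $\alpha_x^V$ depend on the disjoint sets of coordinates $U\setminus W$ and $V\setminus W$. They are therefore independent, and each has mean $\gamma$. So the mean of $\psi$ is
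$$(\gamma\otimes\gamma)\big(\{(a,a):\gamma(\{a\})=0\}\big)=0.$$
Integrating over $x|_W$ finishes the proof.
\end{proof}

\subsection{Intersections of random subtrees}
The next lemma is the only place where well-foundedness is used.

\begin{lemma}\label{coupling}
Let $T$ be well-founded and let $t>0$. There is a sequence $(U_i)_{i=1}^\infty$ of random subsets of $\Gamma$, defined on one probability space, with the following property. If $\mathcal{A}\subset2^\Gamma$ is Borel and $\pp_t\{T\cap U(\omega)\in\mathcal{A}\}>0$, then almost surely there is a non-empty finite $F\subset\nn$ such that $U_i\in\mathcal{A}$ for all $i\in F$ and $\bigcap_{i\in F}U_i$ is finite.
\end{lemma}

\begin{proof}
Fix $s\in T$ and $N\in\nn$. Under $\pp_t$, each child of $s$ receives a zero with the same probability $p=1-\exp(-t2^{-|s|-1})\in(0,1)$. Let $r$ be the least integer with $r\geqslant1/p$. It depends on $s$ but not on $N$.

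We define random points $\omega^1,\ldots,\omega^r$ of $\{0,1\}^\Gamma$. Take $\omega$ with law $\pp_t$, and take variables $\theta_n$, $n>N$, uniform on $\mathbb{R}/\mathbb{Z}$, all of these being independent. For $n>N$ let $\omega^i(s\smallfrown n)=0$ exactly when $\theta_n$ lies in the arc $[i/r,i/r+p)$. At all other nodes let $\omega^i$ agree with $\omega$. Each $\omega^i$ has law $\pp_t$. The $r$ arcs cover the circle, so
\begin{equation}\label{cover}
\bigcap_{i=1}^rU(\omega^i)\ \text{ contains no extension of }s\smallfrown n\text{ for any }n>N.
\end{equation}
We call $(T\cap U(\omega^i))_{i=1}^r$ an \emph{$(s,N)$-sample}. Take infinitely many $(s,N)$-samples for every pair $(s,N)$, all mutually independent. List the sets occurring in them as $(U_i)_{i=1}^\infty$.

Let $\mathcal{A}$ be as in the statement and put $\mathcal{B}=\{\omega:T\cap U(\omega)\in\mathcal{A}\}$. Fix $s\in T$, with $r$ as above. Choose a clopen set $\mathcal{C}\subset\{0,1\}^\Gamma$ with
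$$\pp_t(\mathcal{B}\triangle\mathcal{C})<\pp_t(\mathcal{B})/(2r).$$
Choose $N$ so that $\mathcal{C}$ does not depend on the coordinates $s\smallfrown n$, $n>N$. In an $(s,N)$-sample, $\omega^1\in\mathcal{C}$ if and only if $\omega^i\in\mathcal{C}$. So the event that $\omega^1\in\mathcal{B}$ and $\omega^i\notin\mathcal{B}$ has probability at most $2\pp_t(\mathcal{B}\triangle\mathcal{C})$. It follows that, with positive probability, all of $\omega^1,\ldots,\omega^r$ lie in $\mathcal{B}$. By independence, and because $T$ is countable, the following holds almost surely:
\begin{equation}\label{event}
\text{for every $s\in T$ there are $N$ and an $(s,N)$-sample all of whose sets lie in $\mathcal{A}$.}
\end{equation}

Fix an outcome satisfying \eqref{event}. Call $s\in T$ \emph{good} if there is a non-empty finite $F$ such that $U_i\in\mathcal{A}$ for $i\in F$ and $\bigcap_{i\in F}U_i$ contains only finitely many extensions of $s$. Suppose every child of $s$ which belongs to $T$ is good. Take the $(s,N)$-sample given by \eqref{event}. Add to it the finite families which witness that the nodes $s\smallfrown n\in T$, $n\leqslant N$, are good. By \eqref{cover}, and since every $U_i$ is contained in $T$, the resulting finite family shows that $s$ is good.

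Thus a node of $T$ which is not good has a child in $T$ which is not good. As $T$ has no infinite branch, the root is good. This is the assertion of the lemma.
\end{proof}

\begin{proposition}\label{key}
Let $T$ be well-founded and let $A:L_1(G)\to L_1$ be an operator. Then $AR_kE_T$ is diffuse for every $k\geqslant 0$.
\end{proposition}

\begin{proof}
For $k=0$ there is nothing to prove. For $k\geqslant1$,
$$\int M_n(AR_kE_T)\,dm\leqslant\int_0^\infty2^ke^{-2^kt}\Big(\int M_n(AN_tE_T)\,dm\Big)\,dt.$$
By dominated convergence, it suffices to prove that $AN_tE_T$ is diffuse for each fixed $t>0$. Since $N_tE_T$ is positive, $M_n(AN_tE_T)\leqslant M_n(|A|N_tE_T)$. So we may assume that $A$ is positive and use the notation of Lemma \ref{atoms}. Put
$$\bar\alpha_x=\int\alpha_x^{T\cap U(\omega)}\,d\pp_t(\omega).$$
For each Borel set $K$ we have $(AN_tE_T)^*1_K(x)=\bar\alpha_x(K)$ almost everywhere. We claim that $\bar\alpha_x$ has no atoms for almost every $x$. This gives $\max_{K\in\mathcal{D}_n}\bar\alpha_x(K)\to0$ almost everywhere, and bounded convergence then completes the proof.

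Let $(U_i)$ be the sequence from Lemma \ref{coupling}. By Lemma \ref{atoms}(ii) and Fubini's theorem, almost every $x$ has the following property: almost surely,
$$\Big(\bigcap_{i\in F}U_i,\,U_j,\,x\Big)\notin\mathcal{N}\quad\text{for all non-empty finite }F\subset\nn\text{ and all }j\in\nn.$$
Fix such an $x$. By induction on $|F|$, almost surely
\begin{equation}\label{filter}
\bigcap_{i\in F}\At(U_i,x)\subset\At\Big(\bigcap_{i\in F}U_i,\,x\Big)\quad\text{for all non-empty finite }F\subset\nn.
\end{equation}

Suppose that $\bar\alpha_x(\{a\})>0$ for some $a\in[0,1]$. Then the Borel set $\mathcal{A}=\{U:a\in\At(U,x)\}$ satisfies $\pp_t\{T\cap U(\omega)\in\mathcal{A}\}>0$. Choose an outcome for which both \eqref{filter} and the conclusion of Lemma \ref{coupling} hold, and let $F$ be the set given by that lemma. Then $W=\bigcap_{i\in F}U_i$ is finite, and $a\in\At(W,x)$ by \eqref{filter}. This contradicts Lemma \ref{atoms}(i), and the claim is proved.
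\end{proof}

\begin{proof}[Proof of Theorem \ref{negative}]
First let $T$ be well-founded and let $A:X_T\to L_1$ be an operator. We show that $C=AP_T:Y\to L_1$ is diffuse. Let $C_j$ be the restriction of $C$ to the $j$-th summand of $Y$. Since $C=CP_T$, for each $k$ we have
$$C_k=\sum_{j=1}^\infty C_jD_jV_kE_T=\sum_{j=1}^\infty\big((C_jV_k)R_jE_T-(C_jV_k)R_{j-1}E_T\big).$$
The series converges in operator norm by Lemma \ref{estimates}(ii). Its terms are diffuse by Proposition \ref{key}. By Lemma \ref{diffuse}(i) and (ii), $C$ is diffuse.

Now let $Z=(\oplus_nX_{T_n})_{\ell_1}$. It is the range of the bounded projection $P=\oplus_nP_{T_n}$ on $(\oplus_nY)_{\ell_1}$, a space isometric to $L_1$. If $Z$ contained a complemented copy of $L_1$, there would be operators $B:L_1\to Z$ and $A:Z\to L_1$ such that $AB=(AP)B$ is the identity. By the first paragraph and Lemma \ref{diffuse}(ii), $AP$ is diffuse. This contradicts Lemma \ref{diffuse}(iii). The last assertion of the theorem now follows from Fact \ref{L1}(ii).
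\end{proof}

\begin{remark}
Let $S$ be the tree of all sequences of length at most one. By \eqref{multiplier}, $R_1$ is multiplication by $4/5$ on the span of the Rademacher functions $\chi_{\{(n)\}}$, $n\in\nn$. By \eqref{through} and Khintchine's inequality, $X_S$ contains $\ell_2$. So $X_S$ is a complemented subspace of $L_1$ isomorphic to neither $\ell_1$ nor $L_1$. We record this only for use below. A single example of this kind says nothing about the complexity of $\langle L_1\rangle$, for which trees of all countable orders are needed.
\end{remark}

\section{The Standard Borel Space $\SB$, Complexity and Genericity}

We now state the main results. Items (ii) and (iii) of the first theorem are $L_1$ counterparts of results of Kurka \cite{Ku} on $c_0\oplus Z$ and on $C(K)$ spaces.

\begin{theorem}\label{main}
Each of the following subsets of $\SB$ is complete analytic, and so is not Borel.
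\begin{enumerate}[(i)]
\item The class $\langle L_1\rangle$.
\item The class $\langle L_1\oplus Z\rangle$, for any separable $Z$ containing no copy of $L_1$.
\item The class of spaces isomorphic to $L_1(\mu)$ for some measure $\mu$.
\end{enumerate}
\end{theorem}

Let $\mathbf{C}$ be the class of spaces which are isomorphic to a complemented subspace of $L_1$ but not to $L_1$. The next theorem gives versions for $\mathbf{C}$, relative to $L_1$, of the Bossard and Bourgain genericity studied in \cite{BC}.

\begin{theorem}\label{generic}
\begin{enumerate}[(i)]
\item An analytic subset of $\SB$ which contains an isomorphic copy of each member of $\mathbf{C}$ has a member isomorphic to $L_1$.
\item A separable Banach space into which each member of $\mathbf{C}$ embeds contains a copy of $L_1$.
\item Let $A$ be an operator between separable Banach spaces. If the identity of each member of $\mathbf{C}$ factors through $A$, then so does the identity of $L_1$.
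\end{enumerate}
\end{theorem}

Our last result is the case $p=1$ of the chain theorem of \cite{BRS}.

\begin{corollary}\label{chain}
There are complemented subspaces $(Z_\xi)_{\xi<\omega_1}$ of $L_1$, none of which contains a copy of $L_1$, with the following properties.
\begin{enumerate}[(i)]
\item If $\zeta<\xi$, then $Z_\zeta$ is isomorphic to a complemented subspace of $Z_\xi$, but $Z_\xi$ does not embed into $Z_\zeta$.
\item A separable Banach space into which every $Z_\xi$ embeds contains a copy of $L_1$.
\end{enumerate}
\end{corollary}

\subsection{Complexity}
Theorems \ref{positive} and \ref{negative} show that $T\mapsto X_T$ is Borel and that
\begin{equation}\label{reduction}
X_T\cong L_1\iff T\in IF.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
A separable $L_1(\mu)$ space is finite dimensional or isomorphic to $\ell_1$ or $L_1$. So each of the three sets is a countable union of isomorphism classes, and is analytic by Fact \ref{analytic}(i). By Fact \ref{trees}, it remains to exhibit $IF$ as a Borel preimage of each of them. For $(i)$ this is \eqref{reduction}.

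$(ii)$ Fix an isometric copy of $Y\oplus_1Z$ in $C(2^\nn)$. The map $T\mapsto X_T\oplus Z$ is Borel, by the argument for Theorem \ref{positive}(ii). If $T\in IF$, then $X_T\oplus Z\cong L_1\oplus Z$. Suppose that $T\in WF$ and $X_T\oplus Z\cong L_1\oplus Z$. Then the identity of $L_1$ is the sum of an operator factoring through $X_T$ and an operator factoring through $Z$. Neither space contains $L_1$, so neither operator fixes a copy of $L_1$. This contradicts Fact \ref{L1}(iii).

$(iii)$ Use the map $T\mapsto X_T\oplus X_S$, where $S$ is the tree from the remark at the end of section 4. If $T\in IF$, this space is isomorphic to $L_1$ by Fact \ref{L1}(i). If $T\in WF$, it is not isomorphic to $L_1$ by Theorem \ref{negative}. It contains $\ell_2$, so it is neither finite dimensional nor isomorphic to $\ell_1$.
\end{proof}

\subsection{Genericity}

\begin{proof}[Proof of Theorem \ref{generic}]
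In the three cases, consider respectively the set of trees $T$ such that $X_T$ is isomorphic to a member of the given analytic set, $X_T$ embeds into the given space, or the identity of $X_T$ factors through $A$. This set is analytic by Fact \ref{analytic} and Theorem \ref{positive}(ii). It contains $WF$, because $X_T\in\mathbf{C}$ for $T\in WF$. Since $WF$ is not analytic, the set also contains an ill-founded tree $T$. For this tree $X_T\cong L_1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{chain}]
Suppose $W$ is separable and contains no copy of $L_1$. The trees $T$ for which $X_T$ embeds into $W$ form an analytic set, and this set is contained in $WF$ by \eqref{reduction}. By Fact \ref{trees}, their orders are bounded by a countable ordinal $b(W)$.

We choose well-founded trees $T_\xi$ recursively. Given $(T_\zeta)_{\zeta<\xi}$, let $W_\xi=(\oplus_{\zeta<\xi}X_{T_\zeta})_{\ell_1}$, with $W_0=\{0\}$. By Theorem \ref{negative}, $W_\xi$ contains no copy of $L_1$. Choose $T_\xi\in WF$ with $o(T_\xi)>\max\{\xi,b(W_\xi)\}$, and put $Z_\xi=W_{\xi+1}$. By Theorem \ref{positive}(i), $Z_\xi$ is isometric to a complemented subspace of $L_1$.

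If $\zeta<\xi$, then $Z_\zeta$ is a direct summand of both $W_\xi$ and $Z_\xi$. The subspace $X_{T_\xi}$ of $Z_\xi$ does not embed into $W_\xi$, so $Z_\xi$ does not embed into $Z_\zeta$. This proves $(i)$. If a separable space $W$ without a copy of $L_1$ contained every $Z_\xi$, we would have $\xi<o(T_\xi)\leqslant b(W)$ for all $\xi<\omega_1$, which is impossible. This proves $(ii)$.
\end{proof}

\begin{remark}
By \eqref{through}, the operator $R_1E_T$ factors through $X_T$. We do not know whether every operator on $L_1$ which fixes no copy of $L_1$ factors through some member of $\mathbf{C}$. We also make no claim about the related question of Smith \cite{Sm} on the class of metric spaces whose Lipschitz-free space is isomorphic to $L_1$.
\end{remark}

\end{document}
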